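\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cV}{\mathcal{V}}

\begin{document}

\title[Vanishing pressure limit of Cauchy problem solutions]%
{Vanishing pressure limit of Cauchy problem solutions for one-dimensional gas dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine for which adiabatic exponents the vanishing pressure limit of the
one-dimensional Euler equations is sticky particle dynamics for all bounded
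initial data. For the pressure $\eps\rho^\gamma/\gamma$, we prove that the mass
distribution of every entropy solution lies within
$O\big((\sqrt\eps+\gamma-1)^{1/2}\big)$ of the sticky one. For isothermal gas
this gives convergence for all time at the rate $\eps^{1/4}$, with vacuum
allowed and without any bound on the total variation. Thus the vanishing pressure
criterion justifies the admissibility criteria of E-Rykov-Sinai, Brenier-Grenier,
and Huang-Wang. We also show that for every $\gamma>1$ there are data for which
all entropy solutions converge to a flow that is not sticky, and that the
exponents in our estimate are optimal.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}
This paper concerns the physical origin of the rule that colliding particles of
a pressureless gas stick together. Such a gas is governed by
\begin{equation}
\label{eq:dust}
\begin{split}
\rho_t+(\rho u)_x&=0,\\
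(\rho u)_t+(\rho u^2)_x&=0,
\end{split}
\end{equation}
where $\rho\ge0$ is the density and $u$ is the velocity. We study the Cauchy
problem on $\R$ with measurable initial data satisfying
\begin{equation}
\label{eq:data}
0\le\rho_0\le1,\qquad |u_0|\le1 .
\end{equation}
Any bounded data take this form after a change of units. The total mass may be
infinite.

System~\eqref{eq:dust} has the single characteristic speed $u$, and it is
linearly degenerate. Mass concentrates in finite time, so that $\rho$ becomes a
measure. The conservation laws do not say whether concentrated mass stays together
or flies apart, and the energy inequality does not decide the matter
either~\cite{Bou94}. The following criteria have been used to single out one
solution.

\begin{definition}[Criterion of E, Rykov, and Sinai~\cite{ERS}]
\label{def:ERS}
The admissible solution has density $\rho^S=G^S_{xx}$ and momentum
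$\rho^Su^S=-G^S_{xt}$, where
\begin{equation}
\label{eq:GS}
G^S(x,t):=\max_{z\in\R}\int_0^z\big[x-\xi-t\,u_0(\xi)\big]\,\rho_0(\xi)\,d\xi .
\end{equation}
\end{definition}

For this form of their variational principle, see Refs.~\cite{WHD,HW01}. Put
$m_0(z):=\int_0^z\rho_0$, and let $A$ be a $1$-Lipschitz function such that
$A(m_0(z))=\int_0^z\rho_0u_0$.

\begin{definition}[Criterion of Brenier and Grenier~\cite{BG}]
\label{def:BG}
The admissible solution has density $m_x$ and momentum $A(m)_x$, where $m$ is the
Kruzhkov solution of $m_t+A(m)_x=0$ with initial value $m_0$.
\end{definition}

\begin{definition}[Criterion of Huang and Wang~\cite{HW01}]
\label{def:HW}
A weak solution is admissible if $u_x\le1/t$ and
$\rho u^2\rightharpoonup\rho_0u_0^2$ as $t\to0^+$.
\end{definition}

These criteria select the same solution~\cite{BG,HW01}, which we call the
\emph{sticky solution}. See Ref.~\cite{CHHT} for a recent study of its structure.
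Our proofs use only formula~\eqref{eq:GS}.

Each criterion postulates, in one form or another, that collisions are completely
inelastic. Petrova, Plohr, and Marchesin~\cite{PPM} faced a similar situation for
the linearly degenerate family of a polymer flooding model. They restored a small
neglected effect, adsorption, which makes that family nonlinear, so that standard
admissibility conditions apply. They then let the effect vanish and compared the
limits with the postulated criteria. We follow their program for
system~\eqref{eq:dust}. Here the neglected effect is pressure:
\begin{equation}
\label{eq:euler}
\begin{split}
\rho_t+(\rho u)_x&=0,\\
(\rho u)_t+(\rho u^2+p)_x&=0,\qquad p=\eps\rho^\gamma/\gamma,
\end{split}
\end{equation}
with $\gamma\ge1$ and $0<\eps\le1$. Away from vacuum, this system is strictly
hyperbolic and genuinely nonlinear. It has a global entropy solution for all
data~\eqref{eq:data}; the definition is recalled in Sec.~\ref{sec:background}.

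\begin{definition}[Vanishing pressure admissibility criterion]
\label{def:VP}
Fix $\gamma\ge1$. A solution of system~\eqref{eq:dust} is admissible if its
density and momentum are distributional limits of those of entropy solutions of
system~\eqref{eq:euler} with the same initial data, along some sequence
$\eps\to0^+$.
\end{definition}

This limit was computed for Riemann data by Li~\cite{Li} when $\gamma=1$ and by
Chen and Liu~\cite{CL} when $\gamma>1$. In both cases it is the sticky solution.
Their proofs, like that of Ref.~\cite{PPM}, use explicit Riemann solutions.
Continuous solutions were treated by Peng and Wang~\cite{PW}. Sticky dynamics has
also been derived from viscous pressureless flow~\cite{Boudin} and from granular
gases~\cite{JR}. To our knowledge, it has remained open whether the vanishing
pressure limit is sticky for general data, for which point masses form, grow, and
merge. We show that this holds for all bounded data if and only if $\gamma=1$.

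Given an entropy solution of system~\eqref{eq:euler}, let $m$ be its mass
function, defined by $m_x=\rho$, $m_t=-\rho u$, and $m(0,0)=0$. The mass function
of the sticky solution is $m^S:=G^S_x$. Set
\begin{equation}
\label{eq:delta}
\delta:=\big(\sqrt\eps+\gamma-1\big)^{1/2}.
\end{equation}
Our principal result is the following estimate, in which $C$ denotes an absolute
constant.

\begin{theorem}
\label{thm:main}
Let $1\le\gamma\le3$, and let $(\rho,u)$ be any entropy solution of
system~\eqref{eq:euler} with data~\eqref{eq:data}. For every $t>0$ and every
bounded interval $I$,
\begin{equation}
\label{eq:main}
\int_I|m(x,t)-m^S(x,t)|\,dx\le16\,\delta\,t\,M_I(t)+C\,t\,|I|\,e^{-1/(2\sqrt\eps)} .
\end{equation}
Here $M_I(t)$ is the mass of $\rho(\cdot,t)$ within distance $4\delta t$ of $I$,
and $M_I(t)\le C(|I|+t)$. Moreover, for fixed data and $\delta\to0$,
\[
(\rho,\ \rho u,\ \rho u^2,\ p)\rightharpoonup
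\big(\rho^S,\ \rho^Su^S,\ \rho^S(u^S)^2,\ 0\big)
\]
as Radon measures on $\R\times(0,\infty)$.
\end{theorem}

Taking $\gamma=1$ gives the equivalence of the four criteria.

\begin{corollary}
\label{cor:isothermal}
For isothermal gas and arbitrary bounded data, the criterion of
Def.~\ref{def:VP} admits exactly one solution, namely that of
Defs.~\ref{def:ERS}--\ref{def:HW}. Every family of entropy solutions converges to
it, and the mass functions converge in $L^1_{\rm loc}$ at the rate $\eps^{1/4}$.
\end{corollary}

\begin{remark}
We do not need uniqueness for system~\eqref{eq:euler}, nor traces, nor bounds on
the variation. The only entropy that we use is the mechanical energy.
\end{remark}

For fixed $\gamma>1$, the right side of~\eqref{eq:main} does not tend to zero with
$\eps$. This reflects a phenomenon that Riemann problems do not detect.

\begin{example}
\label{ex:cloud}
Let $\rho_0=u_0=0$ for $|x|>1$, and for $|x|\le1$ let
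\begin{equation}
\label{eq:cloud}
u_0(x)=-x,\qquad
\rho_0(x)=\begin{cases}
(1-x^2)^{1/(\gamma-1)}&\text{if $\gamma>1$},\\
\exp(-2x^2/\sqrt\eps)&\text{if $\gamma=1$}.
\end{cases}
\end{equation}
Write $M$ for the total mass. Without pressure, all particles reach the origin at
$t=1$. The sticky solution is a point mass $M$ at rest for all later times.
\end{example}

\begin{theorem}
\label{thm:rebound}
Consider any family of entropy solutions of system~\eqref{eq:euler} with the
data~\eqref{eq:cloud}, and let $\eps\to0^+$.
\begin{enumerate}
\item[(a)] If $\gamma>1$, then $\rho(x,t)\to|1-t|^{-1}\rho_0(x/|1-t|)$ in
$L^1(\R)$ for each $t\ne1$. Thus the cloud rebounds elastically, and
\[
\int_{-1}^1|m-m^S|(x,2)\,dx\to\frac{\gamma-1}{\gamma}
\ge\frac{\sqrt{\gamma-1}}{\gamma\sqrt\pi}\,M .
\]
\item[(b)] If $\gamma=1$, then
\[
\int_{-1}^1|m-m^S|(x,2)\,dx=\Big(\frac1{\sqrt{2\pi}}+o(1)\Big)\,\eps^{1/4}M .
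\]
\end{enumerate}
\end{theorem}

The data in part~(a) do not depend on $\eps$, so Corollary~\ref{cor:isothermal}
fails for every $\gamma>1$. The two parts also show that neither
$(\gamma-1)^{1/2}$ nor $\eps^{1/4}$ can be replaced by a higher power in
estimate~\eqref{eq:main}, which is uniform over the data~\eqref{eq:data}.

Section~\ref{sec:background} collects the facts that we need about the two
systems. Theorem~\ref{thm:main} is proved in Sec.~\ref{sec:proof}.
Section~\ref{sec:example} treats Example~\ref{ex:cloud} and contains the proof of
Theorem~\ref{thm:rebound}.

\section{Background on gas dynamics and sticky particles}
\label{sec:background}
Throughout this section, $\gamma\ge1$ is arbitrary.

\subsection{Basic notions for barotropic gas}

\subsubsection{Entropy solutions}
The sound speed is $c=\sqrt\eps\,\rho^{(\gamma-1)/2}$. The Riemann invariants are
$u\pm a$, and the specific internal energy is $e$, where
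\[
a(\rho):=\int_1^\rho\frac{c(w)}{w}\,dw,\qquad
e(\rho):=\int_1^\rho\frac{p(w)}{w^2}\,dw .
\]
The energy density is $E:=\rho u^2/2+\rho e$. All densities and fluxes are
understood to vanish where $\rho=0$.

\begin{definition}
\label{def:entropy}
An entropy solution of system~\eqref{eq:euler} with data~\eqref{eq:data} is a
measurable pair $(\rho,u)$, with $\rho\ge0$, such that
\begin{equation}
\label{eq:region}
|u|+a(\rho)\le2\quad\text{almost everywhere on $\{\rho>0\}$},
\end{equation}
and such that Eqs.~\eqref{eq:euler} and the inequality
\begin{equation}
\label{eq:energy}
E_t+[(E+p)\,u]_x\le0
\end{equation}
hold in the sense of distributions on $\R\times[0,\infty)$, with initial values
given by $(\rho_0,u_0)$.
\end{definition}

Such solutions exist for all data~\eqref{eq:data}. For $\gamma>1$, see
DiPerna~\cite{DiP} and Lions, Perthame, Souganidis, and Tadmor~\cite{LPS,LPT};
for $\gamma=1$, see Huang and Wang~\cite{HW02}. They are obtained as
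almost-everywhere limits of artificial viscosity approximations, from which they
inherit the inequality~\eqref{eq:energy} and the invariant
region~\eqref{eq:region}. The data satisfy~\eqref{eq:region} with $1$ in place of
$2$, which leaves room for approximating them.

\subsubsection{Consequences of the invariant region}
We have $c=\sqrt\eps+(\gamma-1)a/2$, so $a\le2$ implies $c\le\delta^2\le\gamma$.
Also $p/\rho=c^2/\gamma$ and $de/da=c/\gamma$. Let $e_{\max}$ be the value of $e$
at which $a=2$. It follows that
\begin{equation}
\label{eq:bounds}
p\le\delta^2\rho,\qquad 0\le e_{\max}-e\le\delta^2(2-a),\qquad |u|\le2-a .
\end{equation}
Furthermore, $a\ge\sqrt\eps\log\rho$, that is,
\begin{equation}
\label{eq:rho-a}
\rho\le\exp(a/\sqrt\eps).
\end{equation}

We call a state with $\rho>0$ \emph{ordinary} if $a\ge-1$ and \emph{rarefied}
otherwise. For ordinary states,
\begin{equation}
\label{eq:ordinary}
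p\le\delta^2\rho,\qquad 0\le e_{\max}-e\le3\delta^2,\qquad |u|\le3 .
\end{equation}
For rarefied states, inequality~\eqref{eq:rho-a} gives
\begin{equation}
\label{eq:rarefied}
\rho\,(2-a)^3\le C\kappa,\qquad\text{where }\kappa:=\exp(-1/\sqrt\eps).
\end{equation}
In particular, all densities and fluxes in~\eqref{eq:euler}
and~\eqref{eq:energy} are bounded for fixed $\eps$ and $\gamma$.

\subsubsection{Propagation of mass}
Let $V\ge2$. Where $|u|>V$, inequalities~\eqref{eq:region} and~\eqref{eq:rho-a}
give $\rho\le\exp(2-|u|)$. Hence $\rho\,(|u|-V)_+\le\exp(2-V)$ almost everywhere.
Integrating $m_t\pm Vm_x=\rho\,(\pm V-u)$ along lines, we obtain
\begin{equation}
\label{eq:propagation}
m_0(x-Vt)-t\exp(2-V)\le m(x,t)\le m_0(x+Vt)+t\exp(2-V).
\end{equation}
This holds at every point because $m$ is Lipschitz. With $V=2$, it shows that for
every interval $I$,
\begin{equation}
\label{eq:local-mass}
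\int_I\rho(x,t)\,dx\le|I|+6t .
\end{equation}

\subsection{Convex potentials, with and without pressure}

\subsubsection{With pressure}
The momentum equation provides a Lipschitz function $q$ with $q_x=\rho u$,
$q_t=-(\rho u^2+p)$, and $q(0,0)=0$. Because $m_t+q_x=0$, there is a $C^{1,1}$
function $G$ on $\R\times[0,\infty)$ with $G_x=m$, $G_t=-q$, and $G(0,0)=0$. Thus
\begin{equation}
\label{eq:hessian}
G_{xx}=\rho,\qquad G_{xt}=-\rho u,\qquad G_{tt}=\rho u^2+p .
\end{equation}
This Hessian is positive semidefinite, so $G$ is convex in $(x,t)$. The
construction is classical; see, for example, Ref.~\cite{Serre}. At $t=0$ we have
$m=m_0$ and $q=A(m_0)$.

\subsubsection{Without pressure}
The integrand in~\eqref{eq:GS} is nonnegative for $\xi<x-t$ and nonpositive for
$\xi>x+t$, so the maximum is attained in $[x-t,x+t]$. As a maximum of affine
functions, $G^S$ is convex. Hence $m^S\in BV_{\rm loc}$, and $G^S_t=-A(m^S)$ at
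points of differentiability.

Following Ref.~\cite{BG}, we apply the chain rule for $BV$
functions~\cite[Theorem~3.99]{AFP}. It yields a Borel function $u^S$, with
$|u^S|\le1$, such that $D[A(m^S)]=u^S\,Dm^S$, where $D$ is the space-time
gradient. Therefore
\begin{equation}
\label{eq:hessian-S}
G^S_{xx}=\rho^S,\qquad G^S_{xt}=-\rho^Su^S,\qquad G^S_{tt}=\rho^S(u^S)^2 .
\end{equation}

\section{Comparison with the sticky solution}
\label{sec:proof}
In this section $1\le\gamma\le3$, so that $\delta\le\sqrt3$, and all constants
$C$ are absolute. Theorem~\ref{thm:main} is deduced at the end of the section
from a pointwise comparison of the two potentials.

\begin{lemma}
\label{lm:main}
Let $y\in\R$ and $T>0$. Put $r:=4\delta T$ and $n:=m(y+r,T)-m(y-r,T)$. Then
\begin{equation}
\label{eq:lemma}
0\le G(y,T)-G^S(y,T)\le r\,n+C\kappa\,T^3/r .
\end{equation}
\end{lemma}

The proof uses the weighted energy of Chemin~\cite{Chemin}, centered at $(y,T)$.
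The new point is that its balance law can be restricted to a superlevel set of a
function built from the tangent planes of $G$, and that the restriction produces a
term of favorable sign. Passing from one entropy inequality to a comparison
principle for a potential is in the spirit of the work of De~Lellis, Otto, and
Westdickenberg~\cite{DOW} on the Burgers equation.

\begin{proof}[Proof of Lemma~\ref{lm:main}]
Write
\[
s:=T-t,\qquad W:=x+s\,u-y,\qquad g:=G^S(y,T).
\]
Thus $W$ is the signed distance by which a freely moving particle would miss $y$
at time~$T$.

\medskip\noindent
\emph{(i) Tangent planes.}
Let $L(x,t)$ be the value at $(y,T)$ of the tangent plane to $G$ at $(x,t)$:
\[
L:=G+(y-x)\,G_x+s\,G_t .
\]
This function is locally Lipschitz, and by Eqs.~\eqref{eq:hessian},
\begin{equation}
\label{eq:dL}
L_x=-\rho W,\qquad L_t=\rho uW+s\,p .
\end{equation}
At the initial time,
$L(x,0)=\int_0^x[y-\xi-Tu_0(\xi)]\,\rho_0(\xi)\,d\xi$. Therefore
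\begin{equation}
\label{eq:L0}
\max_xL(x,0)=g .
\end{equation}
Convexity of $G$ gives $L\le G(y,T)$, and the first inequality
in~\eqref{eq:lemma} follows.

\medskip\noindent
\emph{(ii) A weighted energy inequality.}
For $0<t<T$, define
\begin{gather*}
\Theta:=\tfrac72\,\delta^2(T^2-s^2)+s^2(e_{\max}-e)\ge0,\\
\cF:=\rho\,\big(\tfrac12W^2-\Theta\big),\qquad \cQ:=\cF u+s\,p\,W .
\end{gather*}
With $k:=\tfrac12(x-y)^2-\tfrac72\delta^2(T^2-s^2)-s^2e_{\max}$, we can write
\begin{align*}
\cF&=s^2E+s\,(x-y)\,\rho u+k\,\rho,\\
\cQ&=s^2(E+p)\,u+s\,(x-y)(\rho u^2+p)+k\,\rho u .
\end{align*}
The coefficients $s^2$, $s(x-y)$, and $k$ are smooth, and $s^2\ge0$.
Consequently, \eqref{eq:euler} and~\eqref{eq:energy} imply
\begin{equation}
\label{eq:weighted}
\cF_t+\cQ_x\le\Sigma:=s\,\big[p+2\rho\,(e_{\max}-e)-7\delta^2\rho\big].
\end{equation}
By~\eqref{eq:ordinary},
\begin{equation}
\label{eq:good}
\Sigma\le0\quad\text{and}\quad\Theta\le r^2/4\qquad\text{at ordinary states}.
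\end{equation}
At all states, Eqs.~\eqref{eq:dL} give
\begin{equation}
\label{eq:sign}
\cF L_t+\cQ L_x=s\,p\,\cF-s\,p\,\rho W^2
=-s\,p\,\rho\,\big(\tfrac12W^2+\Theta\big)\le0 .
\end{equation}

\medskip\noindent
\emph{(iii) Localization.}
Let $\varphi:\R\to[0,1]$ be smooth, nondecreasing, and zero on $(-\infty,g]$, and
put $\Phi(z):=\int_g^z\varphi$. For $0<h<T$, define
\[
\chi(t):=\min\{1,s_+/h\},\qquad
\omega(x,t):=\min\big\{1,(r+3s+h-|x-y|)_+/h\big\}.
\]
The function $\chi\,\omega\,\varphi(L)$ is nonnegative and Lipschitz, has compact
support, and vanishes at $t=T$. By~\eqref{eq:L0}, it also vanishes at $t=0$. As
$\cF$, $\cQ$, and $\Sigma$ are locally bounded, it is a legitimate test function
for inequality~\eqref{eq:weighted}. Using~\eqref{eq:sign} to discard the term
that contains $\varphi'$, we obtain
\begin{equation}
\label{eq:tested}
I_++I_-+I_{\rm top}\le\iint\chi\,\omega\,\varphi(L)\,\Sigma\,dx\,dt .
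\end{equation}
Here, with $D_\pm:=\{0<t<T,\ 0<\pm(x-y)-r-3s<h\}$,
\begin{align*}
I_\pm&:=\frac1h\iint_{D_\pm}\chi\,\varphi(L)\,(3\cF\pm\cQ)\,dx\,dt,\\
I_{\rm top}&:=\frac1h\int_{T-h}^T\!\int\omega\,\varphi(L)\,\cF\,dx\,dt .
\end{align*}

On the support of $\chi\,\omega$ we have $|x-y|\le CT$. There, the
bounds~\eqref{eq:bounds} show that rarefied states satisfy $|W|\le CT(2-a)$ and
$\Theta\le CT^2(2-a)$. By~\eqref{eq:rarefied}, such states obey
\begin{equation}
\label{eq:errors}
|\cF|+|\cQ|\le C\kappa T^2,\qquad |L_x|+|L_t|+|\Sigma|\le C\kappa T .
\end{equation}
The support has area at most $CT^2$. By~\eqref{eq:good} and~\eqref{eq:errors},
the right side of~\eqref{eq:tested} is therefore at most $C\kappa T^3$.

\medskip\noindent
\emph{(iv) The boundary terms.}
At an ordinary state in $D_\pm$ we have $3\pm u\ge0$ and
$\pm W\ge r+s\,(3\pm u)\ge r$. By~\eqref{eq:good}, it follows that
$\tfrac12W^2-\Theta\ge\tfrac14r|W|$. Hence
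\begin{align*}
3\cF\pm\cQ&=\rho\,(3\pm u)\big(\tfrac12W^2-\Theta\big)+s\,p\,|W|\\
&\ge\frac r4\,\big[\rho\,(3\pm u)\,|W|+s\,p\big]=\frac r4\,(L_t\mp3L_x).
\end{align*}
At rarefied states, the same inequality holds with an error $C\kappa T^2$,
by~\eqref{eq:errors}. At vacuum both sides vanish.

The quantity $\varphi(L)\,(L_t\mp3L_x)$ is the time derivative of $\Phi(L)$ along
the lines of speed $\mp3$ that fill $D_\pm$. We integrate by parts along these
lines, noting that $\Phi(L)=0$ at $t=0$. Since $L$ is continuous,
\[
\liminf_{h\to0^+}I_\pm\ge\frac r4\,\Phi\big(L(y\pm r,T)\big)-C\kappa T^3 .
\]
For the remaining term, we use $\cF\ge-\rho\,r^2/4-C\kappa T^2$ and the
continuity of $m$:
\[
\liminf_{h\to0^+}I_{\rm top}\ge-\frac{r^2}4\,n-C\kappa T^3 .
\]

\medskip\noindent
\emph{(v) Conclusion.}
Insert these bounds in~\eqref{eq:tested}, and let $\varphi$ increase to the
indicator function of $(g,\infty)$. Then $\Phi(z)\to(z-g)_+\ge z-g$, so
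\[
L(y+r,T)+L(y-r,T)-2g\le r\,n+C\kappa T^3/r .
\]
On the other hand, $L(y,T)=G(y,T)$ and $L_x(x,T)=-(x-y)\,m_x(x,T)$. Therefore
\[
L(y+r,T)+L(y-r,T)\ge2G(y,T)-r\,n .
\]
These two inequalities give the upper bound in~\eqref{eq:lemma}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Both potentials are convex in $x$. We apply the first inequality
of~\eqref{eq:lemma} at $y+r$ and the second at $y$. For almost every $y$,
\begin{align*}
m^S(y,T)&\le\frac{G^S(y+r,T)-G^S(y,T)}{r}\\
&\le\frac{G(y+r,T)-G(y,T)}{r}+n+\frac{C\kappa T^3}{r^2}
\le m(y,T)+2n+\frac{C\kappa T^3}{r^2}.
\end{align*}
The difference quotient over $[y-r,y]$ gives the corresponding lower bound.
Because $\delta^2\ge\sqrt\eps$, we have
$\kappa T^3/r^2\le CT\exp(-1/(2\sqrt\eps))$. Thus
\[
|m-m^S|(y,T)\le2\int_{y-r}^{y+r}\rho(x,T)\,dx+CT\exp\big(-1/(2\sqrt\eps)\big).
\]
Integration over $y\in I$ yields~\eqref{eq:main}, since $4r=16\delta T$. The
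bound on $M_I$ follows from~\eqref{eq:local-mass}.

By~\eqref{eq:local-mass}, $n\le CT$. Also $\kappa\le C\delta^2$, so
Lemma~\ref{lm:main} gives
\[
0\le G(x,t)-G^S(x,t)\le C\,\delta\,t^2 .
\]
Hence the Hessians~\eqref{eq:hessian} converge to~\eqref{eq:hessian-S} as
distributions when $\delta\to0$. Being positive semidefinite, they converge as
Radon measures. Finally, $p\le\delta^2\rho$ tends to zero in $L^1_{\rm loc}$
by~\eqref{eq:local-mass}.
\end{proof}

\section{Rebound of a focusing cloud}
\label{sec:example}
Estimate~\eqref{eq:main} rests on the fact that a nearly isothermal gas cannot
store much internal energy. We now show that the cloud of Example~\ref{ex:cloud}
stores energy of order $\delta^2$ per unit mass, and then releases it.

Gas motions with a linear velocity profile are classical; see
Refs.~\cite{Dyson,Sideris}. Our task is to show that \emph{every} entropy solution
with the data~\eqref{eq:cloud} follows such a motion. It does so exactly if
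$\gamma>1$, and up to an exponentially small error if $\gamma=1$.

Letting $V\to\infty$ in~\eqref{eq:propagation} shows that $|m|\le M/2$. For fixed
$V\ge2$, the same inequalities show that $m$ is within $t\exp(2-V)$ of $\pm M/2$
when $\pm x\ge1+Vt$. Thus the total mass is $M$, and all spatial moments of $\rho$
are locally bounded in time. By~\eqref{eq:bounds} and~\eqref{eq:rho-a}, each
density and flux in~\eqref{eq:euler} and~\eqref{eq:energy} is at most a multiple
of $\sqrt\rho$, with a factor depending on $\eps$ and $\gamma$. By the
Cauchy-Schwarz inequality, each is integrable against any polynomial. We may
therefore use $1$, $x$, and $x^2$ as test functions.

Write $\langle f\rangle:=M^{-1}\int f\rho\,dx$, and let
$\sigma(t):=\langle x^2\rangle^{1/2}$ and $\sigma_0:=\sigma(0)$. Because $\rho$ is
bounded, $\sigma$ has a positive lower bound for fixed $\eps$. Define a comparison
profile with mass $M$ and second moment $M\sigma^2$ by
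\[
B_\sigma(x):=\begin{cases}
(\sigma_0/\sigma)\,\rho_0(\sigma_0x/\sigma)&\text{if $\gamma>1$},\\
M\,(2\pi\sigma^2)^{-1/2}\exp\big(-x^2/(2\sigma^2)\big)&\text{if $\gamma=1$}.
\end{cases}
\]
Set
\begin{gather*}
\cV(\sigma):=\frac1M\int B_\sigma\,e(B_\sigma)\,dx,\\
J:=\langle e\rangle-\cV(\sigma),\qquad K:=\langle u^2\rangle-(\sigma')^2 .
\end{gather*}
The mass equation gives $\sigma\sigma'=\langle xu\rangle$, so $K\ge0$ by the
Cauchy-Schwarz inequality.

It is also a standard fact that $J\ge0$, with equality only if $\rho=B_\sigma$.
Indeed, $H(\rho):=\rho\,e(\rho)$ is strictly convex. On $\{B_\sigma>0\}$, the
function $H'(B_\sigma)$ equals an even quadratic polynomial $P$, and $P\le H'(0)$
elsewhere. Hence $H(\rho)-H(B_\sigma)\ge P\,(\rho-B_\sigma)$, and the right side
has integral zero. For $\gamma=1$ this argument gives
\begin{equation}
\label{eq:KL}
J=\frac\eps M\int\rho\log\frac{\rho}{B_\sigma}\,dx .
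\end{equation}

\subsection{Proof of Theorem~\ref{thm:rebound}}
The theorem is a consequence of the following lemma.

\begin{lemma}
\label{lm:rebound}
For almost every $t$, we have $J=0$ if $\gamma>1$ and $J\le C\eps\kappa$ if
$\gamma=1$. In both cases, $\sigma(t)/\sigma_0\to|1-t|$ locally uniformly as
$\eps\to0^+$.
\end{lemma}

Indeed, for $t\ge1$ the maximum in~\eqref{eq:GS} is attained at $z=1$ if $x>0$
and at $z=-1$ if $x<0$. Thus $m^S=\tfrac12M\operatorname{sign}x$.

If $\gamma>1$, the lemma gives $\rho=B_\sigma$, and this holds for all $t$ because
$m$ is continuous. The convergence in part~(a) follows, and the integral there
tends to $\int|x|\rho_0\,dx=(\gamma-1)/\gamma$. The stated inequality holds because
\[
M\le\int\exp\big(-x^2/(\gamma-1)\big)\,dx=\sqrt{\pi(\gamma-1)} .
\]

If $\gamma=1$, then Eq.~\eqref{eq:KL} and Pinsker's inequality give
$\|\rho-B_\sigma\|_{L^1}\le CM\sqrt\kappa$. Hence $m$ differs from
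$\int_0^xB_\sigma$ by at most $CM\sqrt\kappa$, again for all $t$. The integral in
part~(b) therefore equals $(\sqrt{2/\pi}+o(1))\,M\sigma(2)$. It remains to note
that $\sigma(2)\sim\sigma_0\sim\eps^{1/4}/2$.

\begin{proof}[Proof of Lemma~\ref{lm:rebound}]
We begin with an equation for $\sigma$. The momentum equation gives
$\langle xu\rangle'=\langle u^2\rangle+\langle p/\rho\rangle$. So $\sigma'$ is
locally Lipschitz, $\sigma'(0)=-\sigma_0$, and
$\sigma\sigma''=K+\langle p/\rho\rangle$. By scaling,
\[
-\sigma\,\cV'(\sigma)=\frac1M\int p(B_\sigma)\,dx,
\]
which is a positive multiple of $\sigma^{1-\gamma}$. Since
$p/\rho=(\gamma-1)\,e+\eps/\gamma$, we conclude that
\begin{equation}
\label{eq:sigma}
\sigma''+\cV'(\sigma)=\frac{K+(\gamma-1)J}{\sigma}\ge0 .
\end{equation}
In particular, $\sigma$ is convex.

Next we bound $J$. Let $E_0$ be the initial value of $\langle u^2/2+e\rangle$,
and put
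\[
\Delta(t):=E_0-\tfrac12(\sigma')^2-\cV(\sigma).
\]
The energy inequality says that $\Delta\ge K/2+J\ge0$ for almost every $t$.
Because $u_0=-x$, we have $\Delta(0)=J_0$, the value of $J$ for the initial data.
With $\lambda:=\max\{2,\gamma-1\}$, Eq.~\eqref{eq:sigma} gives
\[
\Delta'=-\frac{\sigma'}{\sigma}\,\big[K+(\gamma-1)J\big]
\le\lambda\,\max\Big\{-\frac{\sigma'}{\sigma},0\Big\}\,\Delta .
\]
By Gronwall's inequality and the convexity of $\sigma$,
\begin{equation}
\label{eq:gronwall}
\Delta(t)\le J_0\,\Big(\sigma_0\big/\min_{[0,t]}\sigma\Big)^\lambda .
\end{equation}

If $\gamma>1$, then $\rho_0=B_{\sigma_0}$. Hence $J_0=0$ and $\Delta=J=0$.

If $\gamma=1$, then $\rho_0$ is a Gaussian of variance $\sqrt\eps/4$ from which at
most the fraction $\exp(-2/\sqrt\eps)=\kappa^2$ of the mass has been removed. Thus
$\sigma_0^2\le\sqrt\eps/4$ and $\sigma_0^2\sim\sqrt\eps/4$. Among centered
Gaussians $B$ of mass $M$, the profile $B_{\sigma_0}$ minimizes
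$\int\rho_0\log(\rho_0/B)$. Therefore
\[
J_0\le-\eps\log(1-\kappa^2)\le2\eps\kappa^2 .
\]
In this case $\cV(\sigma)=-\eps\log\sigma+\text{const}$, so $\Delta\ge0$ implies
$\eps\log(\sigma_0/\sigma)\le\sigma_0^2/2+J_0$. Hence
$(\sigma_0/\sigma)^2\le C\kappa^{-1/4}$, and~\eqref{eq:gronwall} gives
$J\le\Delta\le C\eps\kappa^{7/4}\le C\eps\kappa$.

Finally we identify the limit of $R:=\sigma/\sigma_0$. Put
$\nu:=-\cV'(\sigma_0)/\sigma_0$. This number is a constant multiple of $\eps$ if
$\gamma>1$, and it equals $\eps/\sigma_0^2\sim4\sqrt\eps$ if $\gamma=1$. In either
case $\nu\to0$. Equation~\eqref{eq:sigma} and the bounds on $\Delta$ give
\begin{equation}
\label{eq:R}
R''\ge\nu R^{-\gamma},\qquad
(R')^2=1+2\nu\int_1^Rw^{-\gamma}\,dw+o(1),
\end{equation}
where $o(1)$ is uniform in $t$. Moreover, $R(0)=1$ and $R'(0)=-1$.

Let $R_\eps:=\nu^{2/(2\gamma-1)}$, and fix $R_1>1$. By~\eqref{eq:R}, $|R'|\to1$
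uniformly on the set where $R_\eps\le R\le R_1$. As $R'$ is continuous, $R$
decreases to $R_\eps$ in time $1+o(1)$. On the interval where $R\le R_\eps$, we
have $|R'|\le2$ and $R''\ge\nu^{-1/(2\gamma-1)}$. This interval therefore has
length at most $4\nu^{1/(2\gamma-1)}$, which tends to zero. Afterwards
$R'=1+o(1)$ until $R$ reaches $R_1$. Since $R_1$ is arbitrary, $R\to|1-t|$ locally
uniformly.
\end{proof}

\subsection{Comments on polytropic gas}
We close with two observations for fixed $\gamma>1$.

First, a limit can fail to be sticky only if the density reaches the order
$\eps^{-1/(\gamma-1)}$. To see this, note that there are no rarefied states once
$\sqrt\eps\le(\gamma-1)/2$. The proof of Lemma~\ref{lm:main} then has no error
terms, and it uses only the inequalities~\eqref{eq:ordinary}. These remain true
if we replace $e_{\max}$ by $e(\|\rho\|_\infty)$ and $\delta^2$ by
$\eps\|\rho\|_\infty^{\gamma-1}/(\gamma-1)$. Hence every family of entropy
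solutions with $\eps\|\rho\|_\infty^{\gamma-1}\to0$ converges to the sticky
solution. The Riemann solutions of Ref.~\cite{CL} have density
$O(\eps^{-1/\gamma})$, which explains why they show no rebound.

Second, in Example~\ref{ex:cloud} a positive mass of particles arrives at one
point at one instant without having collided earlier. We do not know whether the
limit is sticky for all data that avoid such focusing. For those data, and
$1<\gamma\le3$, Theorem~\ref{thm:main} shows that every limit lies within
$O(\sqrt{\gamma-1})$ of the sticky solution.

\end{document}
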